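\documentclass{amsart}
\usepackage{fullpage}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem*{claim*}{Claim}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\bdry}{\partial}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\fr}{\operatorname{fr}}

\begin{document}
\baselineskip 14pt

\title{A note on the minimal predecessors of fibered knots}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Every fibered knot lies above exactly one minimal knot in the strong homotopy-ribbon order. The reason is that a surface diffeomorphism which extends over the fiber of a fibered homology $S^1\times B^3$ also extends over a handlebody.
\end{abstract}
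\maketitle

Gordon asked whether a knot that is minimal under ribbon concordance lies below every knot concordant to it \cite[Question 6.1]{gordon}. For the unknot $U$ this is the Slice-Ribbon Conjecture. Any two concordant knots lie below a common knot, so the issue is whether two ways of simplifying one knot can end at different places. We show that they cannot when that knot is fibered.

\begin{theorem}\label{thm:unique}
Every fibered knot in $S^3$ has exactly one predecessor that is minimal with respect to $\leq_h$.
\end{theorem}

Following Agol and Ren \cite{agolren}, we write $J\leq_h K$, and call $J$ a {\em predecessor} of $K$, if there is a concordance from $J$ to $K$ in a homotopy $S^3\times[0,1]$ whose exterior is built on the exterior of $J$ using only $1$-- and $2$--handles. Every ribbon concordance has this form. The relation $\leq_h$ is a partial order \cite{agol,agolren}, and the predecessors of a fibered knot are fibered \cite{silver,kochloukova,sun}. We write $-K$ for the reversed mirror image of $K$.

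Gordon's question for arbitrary concordances is not settled here, even between fibered knots, since the knot lying above both need not be fibered. What we settle is its $\leq_h$ version for all concordances with fibered exterior (Theorem~\ref{thm:main}).

The strategy comes from Baker \cite{baker}. He proved that fibered knots supporting the tight contact structure are minimal, and he deduced from work of Miyazaki \cite{miyazaki} that two of them agree if $K_1\#-K_0$ is ribbon. As Miyazaki observed, the deduction needs nothing but minimality \cite[Remark 6]{baker}. Theorem~\ref{thm:unique} would therefore follow from the Slice-Ribbon and smooth Poincar\'e Conjectures together; compare \cite[Corollary 1.14]{agolren}. Without these conjectures, Agol and Ren state that two minimal predecessors of a fibered knot agree provided both are hyperbolic of genus at most $3$ \cite[end of \S1.2]{agolren}. We remove both restrictions by proving the case of the Slice-Ribbon Conjecture that Baker's argument requires.

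\begin{theorem}\label{thm:handlebody}
Let $\Phi$ be an orientation-preserving diffeomorphism of a compact, connected, oriented $3$--manifold $N$ with nonempty connected boundary. If $\Phi_*-1$ is surjective on $H_1(N;\Z)$, then $\Phi|_{\bdry N}$ extends over a handlebody.
\end{theorem}

Casson and Gordon reach this conclusion when the boundary of the mapping torus carries its fundamental group \cite{cassongordon}. Here $\pi_1(\bdry N)\to\pi_1(N)$ may instead be injective, and then the handlebody bears no relation to $N$; see Remark~\ref{rem:square}. As in Bonahon's study of the cobordism of surface diffeomorphisms \cite{bonahon}, we cut $N$ into a compression body, $I$--bundles, and periodic pieces. The new point is that the homological hypothesis arranges these pieces in a directed tree, and a sink of that tree can always be exchanged for a compression body.

\medskip
Manifolds are smooth, compact and oriented, diffeomorphisms preserve orientation, and homology has integer coefficients unless others are shown. A ball counts as a handlebody. A {\em compression body} is obtained from $F\times[0,1]$, for a surface $F$, by attaching $2$-- and $3$--handles along $F\times\{0\}$. A diffeomorphism $\phi$ of $F$ {\em compresses to} $\phi'$ if it extends from $F\times\{1\}$ over a compression body and restricts to a conjugate of $\phi'$ on the inner boundary. For monodromies of knots, the extension must be the identity on $\bdry F\times[0,1]$. This relation is transitive and depends only on isotopy classes. For closed $F$, compressing to the empty surface means extending over a union of handlebodies.

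We use two results on fibered knots, in the form given by Agol and Ren \cite[Theorems 1.7 and 1.13]{agolren}.
\begin{enumerate}[(A)]
\item (Casson--Gordon \cite{cassongordon}) For fibered knots $J$ and $K$, we have $J\leq_h K$ if and only if the monodromy of $K$ compresses to that of $J$.
\item (Miyazaki \cite{miyazaki}) Let $J$ be fibered and let $K_1,\dots,K_n$ be prime and fibered. Then $J\leq_h K_1\#\cdots\#K_n$ if and only if there are knots $J_i\leq_h K_i$ such that the prime summands of $J_1\#\cdots\#J_n$ are those of $J$ together with some pairs $P,-P$.
\end{enumerate}
By (A), a proper predecessor of a fibered knot has smaller genus. In particular every fibered knot has at least one minimal predecessor. Part (2) of the next lemma is the argument of Baker and Miyazaki.

\begin{lemma}\label{lem:minimal}
\begin{enumerate}[(1)]
\item A fibered knot is minimal if and only if its prime summands are minimal and include no pair $P,-P$.
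\item If $K_0$ and $K_1$ are minimal fibered knots and $U\leq_h K_1\#-K_0$, then $K_0=K_1$.
\end{enumerate}
\end{lemma}
\begin{proof}
Part (1) is immediate from (B). In (2), the prime summands of $K_1\#-K_0$ are minimal by (1), so by (B) they fall into pairs $P,-P$. By (1) again, each pair has one member from $K_1$ and one from $-K_0$. Hence $K_0$ and $K_1$ have the same prime summands.
\end{proof}

\medskip
We turn to Theorem~\ref{thm:handlebody}. Call an automorphism $\Phi$ of a finitely generated abelian group $H$ {\em acyclic} if $\Phi-1$ is surjective. Equivalently, there is no nonzero $\Phi$--invariant homomorphism $H\to\Z/p$ for any prime $p$. Acyclicity passes to invariant quotients. It also passes to invariant subgroups, because by Nakayama's Lemma $\Phi-1$ then has an inverse which is a polynomial in $\Phi$.

When $\Phi$ permutes finitely many objects, the {\em return map} of one of them is the first positive power of $\Phi$ that preserves it. If $\Phi$ permutes the summands of a direct sum, then $\Phi$ is acyclic exactly when the return map of each summand is. A pair $(N,\Phi)$ satisfying the hypotheses of Theorem~\ref{thm:handlebody} is {\em admissible}.

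\begin{lemma}\label{lem:connected}
\begin{enumerate}[(1)]
\item Let $\Psi$ be a diffeomorphism of a connected $3$--manifold $Q$ preserving a nonempty compact surface $R\subset\bdry Q$. If $\Psi$ is acyclic on $H_1(Q,R)$, then $R$ is connected.
\item Let $(N,\Phi)$ be admissible and let $V$ be a connected, $\Phi$--invariant submanifold that is a neighborhood of $\bdry N$. If $Q$ is a component of $\overline{N-V}$, then its return map is acyclic on $H_1(Q,\bdry Q)$, and $\bdry Q$ is connected.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) The map $\Psi$ is acyclic on the quotient $\widetilde H_0(R)$ of $H_1(Q,R)$. If the components of $R$ form several orbits, summing the coefficients over one orbit gives an invariant surjection $\widetilde H_0(R)\to\Z$. If they form one cycle $R_1,\dots,R_m$, then $\sum c_iR_i\mapsto\sum ic_i$ is an invariant surjection onto $\Z/m$. So $m=1$.

(2) As $V$ is connected, $H_1(N)$ surjects onto $H_1(N,V)=\bigoplus_Q H_1(Q,\bdry Q)$. Now apply (1).
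\end{proof}

Suppose that $N$ has nonempty boundary and that the mapping torus $W$ of $\Phi$ is connected, though $N$ need not be. Call $W$ {\em good} if $H_1(W)\cong\Z$ and $H_1(W,\bdry W)=0$. By the Wang sequence and Lemma~\ref{lem:connected}(1), this holds exactly when a component of $N$ with its return map is admissible.

If $W$ is good, then $H_3(W)\cong H^1(W,\bdry W)=0$, so $H_2(W)$ is finite because $\chi(W)=0$. Its torsion is that of $H^3(W)\cong H_1(W,\bdry W)=0$. Thus
\begin{equation}\label{eq:good}
H_2(W)=0,\qquad H_2(W,\bdry W)\cong H^2(W)=0,\qquad H_1(\bdry W)\cong H_1(W)\cong\Z.
\end{equation}
We will also use the following consequence.
\begin{itemize}
\item[$(*)$] If $W$ is good and $X$ is $W$ or $\bdry W$, then every connected, two-sided, properly embedded hypersurface of $X$ that is a subbundle over the circle separates $X$.
\end{itemize}
Indeed, a nonseparating one would be dual to a nonzero class in $H^1(X;\Q)$ that vanishes on the hypersurface. But $H^1(X;\Q)$ is spanned by the class of the fibration, which does not vanish there.

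A {\em standard decomposition} of $(N,\Phi)$ is a finite, $\Phi$--invariant collection of disjoint, properly embedded annuli, possibly empty, with two properties. First, the return map of each annulus preserves its sides. Second, each piece $P$ of $N$ cut along the annuli has one of the following types, where the frontier $\fr P$ is the union of the copies of annuli in $\bdry P$.
\begin{itemize}
\item[(I)] $P$ is an $I$--bundle over a surface, and $\fr P$ is a union of components of its vertical boundary.
\item[(P)] The return map of $P$ is isotopic, as a map of the pair $(P,\fr P)$, to a periodic diffeomorphism.
\end{itemize}

\begin{lemma}\label{lem:sink}
If the mapping torus $W$ of $(N,\Phi)$ is good and $(N,\Phi)$ has a standard decomposition, then $\Phi|_{\bdry N}$ extends over a union of handlebodies.
\end{lemma}
\begin{proof}
We induct on the number of orbits of pieces. Each orbit $e$ of annuli sweeps out a two-sided hypersurface $E_e\subset W$. The return map of an annulus preserves its orientation. If it preserves each boundary circle, then $E_e\cong T^2\times[0,1]$ and we call $e$ {\em straight}. If it exchanges the boundary circles, then $H_1(E_e)\cong\Z\oplus\Z/2$ and we call $e$ {\em flipped}. By $(*)$ every $E_e$ separates, so the graph dual to the $E_e$ is a tree.

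Let $W'$ and $W''$ be the two sides of $E_e$. Since $\bdry W\cup W''$ is connected, $H_1(W',\bdry W')\cong H_1(W,\bdry W\cup W'')$ is a quotient of $H_1(W,\bdry W)=0$. The same holds for $W''$. By \eqref{eq:good} the Mayer--Vietoris sequence
\[0\to H_1(E_e)\to H_1(W')\oplus H_1(W'')\to\Z\to0\]
is exact, so the middle group is $\Z^3$ or $\Z^2\oplus\Z/2$. Both summands are infinite, because both sides fiber over the circle. Hence exactly one summand is $\Z$, and exactly one side of $E_e$ is good. Direct the edge $e$ away from its good side.

A finite directed tree has a sink $v$. Let $P$ be a piece in the corresponding orbit, let $P^*$ be the union of that orbit, and let $W_v$ be the mapping torus of $\Phi|_{P^*}$. From now on $e$ ranges over the edges at $v$. The side $W_e$ of $E_e$ that does not contain $W_v$ is good. It is the mapping torus of $\Phi$ on a submanifold $N_e$, which inherits a standard decomposition with fewer orbits of pieces. By induction each $\Phi|_{\bdry N_e}$ extends over a union of handlebodies. It therefore suffices to prove that
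\begin{equation}\label{eq:goal}
\Phi|_{\bdry N}\ \text{ compresses to }\ \bigsqcup_e\Phi|_{\bdry N_e}.
\end{equation}
When there are no edges the right side is empty, and \eqref{eq:goal} is the base of the induction.

Put $M_v=W_v\cap\bdry W$ and $M_e=W_e\cap\bdry W$. Since $W_e$ is good, $H_i(W_e,\bdry W_e)=0$ for $i=1,2$. The sequence of the triple $(W_e,\bdry W_e,M_e)$ and excision then show that $H_1(E_e,\bdry E_e)\to H_1(W_e,M_e)$ is an isomorphism. In the Mayer--Vietoris sequence
\[\bigoplus_e H_1(E_e,\bdry E_e)\to H_1(W_v,M_v)\oplus\bigoplus_e H_1(W_e,M_e)\to H_1(W,\bdry W)=0\]
the first map is thus surjective and has injective second coordinate. This forces $H_1(W_v,M_v)=0$. Put $R=P\cap\bdry N$ and $R^*=P^*\cap\bdry N$. The Wang sequence now gives that
\begin{equation}\label{eq:acyclic}
\Phi\ \text{ is acyclic on }\ H_1(P^*,R^*).
\end{equation}
In particular $R$ is connected, by Lemma~\ref{lem:connected}(1).

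Suppose that $P$ has type (I). If $\fr P$ were the whole vertical boundary, then $H_1(P,R)$ would be $\Z$ or $\Z/2$. Neither group has an acyclic automorphism, contrary to \eqref{eq:acyclic}. So some vertical annulus lies in $\bdry N$. Then $P$ is a handlebody if $\fr P$ is empty, and otherwise $P$ is obtained from a collar of $\fr P$ by attaching $1$--handles. Consequently the region between $\bdry N$ and a pushed-in copy of $\bigsqcup_e\bdry N_e$ is a compression body. It is invariant after an isotopy of $\Phi$, which proves \eqref{eq:goal}.

Now suppose that $P$ has type (P). After an isotopy preserving the annuli, $\Phi|_{P^*}$ generates a finite cyclic group $G$. The quotient $O=P^*/G$ is a connected $3$--manifold, and $P^*\to O$ is a $G$--cover branched along disjoint circles and properly embedded arcs. We call the endpoints of these arcs {\em cone points}. The {\em monodromy} of a cone point is the element of $G$ assigned to a small positive loop about it in $\bdry O$. The two ends of an arc have inverse monodromies.

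The surface $\bdry O$ is the union of $B=R^*/G$ and one surface $A_e$ for each edge. If $e$ is straight, $A_e$ is an annulus without cone points. If $e$ is flipped, $A_e$ is a disk with two cone points, and the monodromy of each is the unique involution $\iota\in G$. The surface $B$ is connected because $R$ is. It is planar, since a nonseparating curve in $B$ missing the cone points would give a torus in $\bdry W$ violating $(*)$.

The cone points of $B$ can be grouped into pairs with inverse monodromies. Those of order greater than $2$ are paired by the branch arcs. Those of order $2$ are even in number, since each $A_e$ contains an even number.

\begin{claim*}
If some edge at $v$ is flipped, then $B$ has a cone point of order $2$.
\end{claim*}
Suppose not. Let $\gamma$ be the union of the branch arcs of order $2$, and let $Z=\bigcup_eA_e$. Then $\gamma$ misses $B$, and $\bdry\gamma$ has an even number of points in each component of $Z$. So $[\gamma]\in H_1(O,Z;\Z/2)$ comes from $H_1(O;\Z/2)$. The natural map $W_v\to O$ is a circle bundle away from the branch set, so it is surjective on $H_1$. As $H_1(W_v,M_v)=0$, it follows that $H_1(B)\to H_1(O)$ is surjective. Since $B$ is planar, $H_1(B)$ is generated by its boundary circles, and these lie in $Z$. Therefore $[\gamma]=0$.

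By duality, the Thom class of $\gamma$ vanishes in $H^2(O,B;\Z/2)$. Hence there is a class $\xi\in H^1(O-\gamma,B;\Z/2)$ taking the value $1$ on every meridian of $\gamma$. The branching along $\gamma$ has order $2$, so the pullback of $\xi$ vanishes on the meridians of the preimage of $\gamma$. It extends uniquely to a class $\tilde\xi\in H^1(P^*,R^*;\Z/2)$, which is $G$--invariant. Take a flipped edge $e$ and a properly embedded arc $\alpha\subset A_e$ separating the two cone points. Relative to $B$, the arc $\alpha$ is homologous to a meridian of $\gamma$. So $\tilde\xi$ takes the value $1$ on a lift of $\alpha$. This contradicts \eqref{eq:acyclic} and proves the Claim.

\smallskip
Regard $B$ as a sphere with holes. Choose disjoint simple closed curves in its interior, missing the cone points, that cut off disjoint regions as follows.
\begin{itemize}
\item For each straight edge $e$, one curve surrounds just the two holes $\bdry A_e$.
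\item For each pair of cone points, one curve surrounds just that pair, with the exception in the next item.
\item If there are flipped edges $e_1,\dots,e_r$ with $r\geq1$, the Claim provides a pair $x,x'$ of order $2$. For this pair use instead the boundaries of nested disks $D_0\subset\dots\subset D_{r+1}$. Here $D_0$ contains just $x$, the region $D_i-D_{i-1}$ contains just the hole $\bdry A_{e_i}$ for $1\leq i\leq r$, and $D_{r+1}-D_r$ contains just $x'$.
\end{itemize}
The monodromy around $\bdry A_{e_i}$ is $\iota^2=1$. Hence the curves $\bdry D_0,\dots,\bdry D_r$ have monodromy $\iota$, and all the other chosen curves have trivial monodromy.

Attach $2$--handles to $\bdry N\times[0,1]$ along the preimage in $R^*$ of these curves. The map $\Phi$ extends over the handles, compatibly with the action of $G$. In the quotient, the effect on $B$ is to cut along the curves and cap off with disks, each containing a cone point if its boundary has nontrivial monodromy. This produces spheres with at most two cone points, together with one surface $A_e'$ for each edge. For straight $e$, the surface $A'_e$ is an annulus without cone points. For flipped $e$, it is a disk with two cone points of monodromy $\iota$. In both cases $\bdry A_e'=\bdry A_e$. The spheres are covered by spheres, which we fill with $3$--handles.

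Let $F_e=N_e\cap\bdry N$, and let $\widetilde A_e$ and $\widetilde A_e'$ be the $G$--covers of $A_e$ and $A_e'$. We have compressed $\Phi|_{\bdry N}$ to a map of $\bigsqcup_e(F_e\cup\widetilde A_e')$, while $\bdry N_e=F_e\cup\widetilde A_e$. Choose a diffeomorphism $A_e'\to A_e$ that is the identity on the boundary and matches the cone points. It preserves monodromy, so it lifts to a $G$--equivariant map $h\colon\widetilde A_e'\to\widetilde A_e$. Over each boundary circle $h$ is an element of $G$, and we may arrange that it is the identity over one of them.

If $e$ is flipped, there is only one boundary circle, and we extend $h$ by the identity of $F_e$. If $e$ is straight, then $h=\Phi^k$ over the second circle for some $k$. By $(*)$ applied to $\bdry W_e$, each boundary torus of $E_e$ separates $\bdry W_e$. Thus $F_e$ is the disjoint union of two $\Phi$--invariant surfaces, one meeting the preimage of each circle. Extend $h$ by the identity on the first and by $\Phi^k$ on the second. In either case $h$ conjugates the compressed map to $\Phi|_{\bdry N_e}$. This proves \eqref{eq:goal}.
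\end{proof}

The next two lemmas remove spheres and tori from $N$ without losing admissibility.

\begin{lemma}\label{lem:spheres}
If $(N,\Phi)$ is admissible and $\bdry N$ is not a sphere, then $\Phi|_{\bdry N}$ is also the boundary map of an admissible pair $(N_1,\Phi_1)$ with $N_1$ irreducible. If $\bdry N$ is compressible in $N$, it is compressible in $N_1$.
\end{lemma}
\begin{proof}
We follow the usual proof that prime decompositions are unique. Call a connected submanifold $C\subset N$ a {\em core} if it is a neighborhood of $\bdry N$, its frontier consists of spheres, and the manifold $\widehat C$ obtained by capping these spheres is irreducible. Cores exist by Kneser's theorem. The groups $H_1(\widehat C)=H_1(C)$ and $\pi_1(\widehat C)=\pi_1(C)$ inject into those of $N$. If $C'\subset C$ are cores, then the frontier spheres of $C'$ bound balls in $\widehat C$. So there is a diffeomorphism $\widehat{C'}\to\widehat C$ which is the identity on $C'$.

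Any two cores $C,C'$ are joined by a finite chain of such inclusions. To see this, make their frontiers transverse. If they meet, take a disk $D$ in the frontier of $C'$ bounded by an innermost circle of intersection. If $D\subset C$, then $D$ separates $C$ because $\widehat C$ is irreducible; cut $C$ along $D$ and keep the part containing $\bdry N$. Otherwise add a neighborhood of $D$ to $C$. Either move gives a core that is nested with $C$ and whose frontier meets that of $C'$ in fewer circles. Once the frontiers are disjoint, the component of $C\cap C'$ containing $\bdry N$ is a core inside both.

Fix a core $C$ and let $N_1=\widehat C$. We obtain a diffeomorphism $\widehat{\Phi(C)}\to\widehat C$ that is the identity on $\bdry N$ and commutes with the injections into $H_1(N)$. Let $\Phi_1$ be its composition with the map $\widehat C\to\widehat{\Phi(C)}$ induced by $\Phi$. Then $H_1(N_1)\to H_1(N)$ is an equivariant injection, so $\Phi_1$ is acyclic. The last assertion follows from the Loop Theorem.
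\end{proof}

\begin{lemma}\label{lem:tori}
Let $(N,\Phi)$ and $V$ be as in Lemma~\ref{lem:connected}(2), and suppose that the frontier of $V$ consists of tori. Then these tori can be filled with solid tori so that $\Phi|_V$ extends to an admissible pair $(N',\Phi')$.
\end{lemma}
\begin{proof}
By Lemma~\ref{lem:connected}, each component $Q$ of $\overline{N-V}$ is bounded by a single torus $T$. Let $\lambda$ be the slope on $T$ that vanishes in $H_1(Q;\Q)$, and replace $Q$ by a solid torus with meridian $\lambda$. As $\Phi$ permutes these slopes, $\Phi|_V$ extends to a diffeomorphism $\Phi'$ of the resulting manifold $N'$.

Suppose that $\xi\in H^1(N';\Z/p)$ is nonzero and invariant. Then $\xi|_V\neq0$. We show that $\xi|_T$ extends to a class on $Q$ that is invariant under the return map $\Psi$. Doing this for one $Q$ in each orbit and transporting by $\Phi$ extends $\xi|_V$ to a class on $N$. That class is invariant, since $H^1(N;\Z/p)$ injects into the sum of the corresponding groups for $V$ and the $Q$. This contradicts admissibility.

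If $\xi|_T=0$, extend by zero. Otherwise $\xi|_T$ spans the annihilator of $\lambda$ in $H^1(T;\Z/p)$. So the sign $\epsilon$ by which $\Psi$ acts on $H_1(T)/\langle\lambda\rangle$ equals $1$ in $\Z/p$. The image of $H^1(Q)\to H^1(T)$ is infinite cyclic and annihilates $\lambda$, so $\Psi$ acts on it by $\epsilon$. Hence the subspace $H^1(Q)\otimes\Z/p$ of $H^1(Q;\Z/p)$ has a nonzero quotient on which $\Psi$ acts trivially. It therefore contains a nonzero invariant class $\zeta$, and $\zeta|_T$ annihilates $\lambda$. The kernel of restriction to $T$ is $H^1(Q,T;\Z/p)$, which has no nonzero invariant class by Lemma~\ref{lem:connected}(2). So $\zeta|_T\neq0$, and a multiple of $\zeta$ is the required extension.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:handlebody}]
We induct on the genus $g$ of $\bdry N$. The case $g=0$ is trivial. If $g=1$, then $\Phi$ preserves the slope that vanishes in $H_1(N;\Q)$, so $\Phi|_{\bdry N}$ extends over a solid torus. Let $g\geq2$.

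Suppose first that $\bdry N$ is compressible. By Lemma~\ref{lem:spheres} we may take $N$ to be irreducible. There is then a compression body $V\subset N$ with outer boundary $\bdry N$ such that $\overline{N-V}$ has incompressible boundary, and $V$ is unique up to isotopy \cite[Theorem 2.1]{bonahon}. Isotope $\Phi$ to preserve $V$. Each component $Q$ of $\overline{N-V}$ has connected boundary by Lemma~\ref{lem:connected}, and this boundary has genus less than $g$. Moreover $H_1(\overline{N-V})$ injects into $H_1(N)$, because $N$ is obtained from $\overline{N-V}$ by attaching $1$--handles (unless $V=N$, in which case we are done). So each $Q$ with its return map is admissible. By induction we may replace the $Q$ equivariantly by handlebodies, and their union with $V$ is a handlebody.

By Lemma~\ref{lem:spheres} and the preceding case, we may now assume that $N$ is irreducible and that $\bdry N$ is incompressible. We use the characteristic decomposition of Jaco--Shalen and Johannson \cite{jacoshalen,johannson} together with Thurston's Hyperbolization Theorem; see \cite{bonahonsurvey} for an account. These give a system of disjoint essential annuli and tori in $N$, unique up to isotopy, such that each piece $P$ satisfies one of the following.
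\begin{enumerate}[(i)]
\item $P$ is an $I$--bundle with horizontal boundary $P\cap\bdry N$.
\item $P$ is Seifert fibered, and $P\cap\bdry N$ is a union of fibers.
\item $P-\fr P$ has a complete hyperbolic metric of finite volume with totally geodesic boundary.
\end{enumerate}
In case (iii), every diffeomorphism of $(P,\fr P)$ is isotopic to a periodic one, by Mostow rigidity and the isotopy theorem for Haken manifolds with boundary pattern \cite{waldhausen,johannson}.

Isotope $\Phi$ to preserve this system and a bicollar of it. Replace each annulus by the two annuli bounding its bicollar. Then no return map exchanges the sides of an annulus, and the new pieces have type (I). For each boundary torus of a Seifert piece that meets $\bdry N$, add to the system a parallel copy pushed into that piece, again invariantly. Remove invariant open bicollars of all the tori, and let $V$ be the component containing $\bdry N$. Let $(N',\Phi')$ be the admissible pair given by Lemma~\ref{lem:tori}. If $\bdry N'$ is compressible we are done by the first case, so assume that it is not.

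We check that the annuli give a standard decomposition of $(N',\Phi')$. Two facts are used. A diffeomorphism $z\mapsto\pm z+c$ of a flat torus that has finite order extends periodically over any solid torus filling. Two diffeomorphisms of a solid torus that agree on the boundary are isotopic relative to the boundary.

The $I$--bundles have type (I). On a hyperbolic piece the return map is isotopic to a periodic map $f$. The stabilizer in $\langle f\rangle$ of a frontier torus preserves the filling slope, so it acts by maps $z\mapsto\pm z+c$. Hence $f$ extends periodically over the added solid tori, and the filled piece has type (P).

Every other piece of $N'$ is a solid torus $P$, obtained by filling a collar of a boundary torus of a Seifert piece. Its boundary is divided into parallel annuli, which lie alternately in $\fr P$ and in $\bdry N'$. Their cores are essential in $\bdry N'$, so they are not meridians of $P$. The return map thus preserves two distinct slopes, and so acts on $H_1(\bdry P)$ by $\pm1$. After spacing the annuli evenly, we can isotope it, preserving the annuli, to a map $z\mapsto\pm z+c$ of finite order on $\bdry P$. So $P$ has type (P).

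Lemma~\ref{lem:sink} now shows that $\Phi'|_{\bdry N'}=\Phi|_{\bdry N}$ extends over a handlebody.
\end{proof}

\medskip
Let $K_0$ and $K_1$ be fibered knots in $S^3$ with fibers $S_i$ and monodromies $\phi_i$. Say that they are {\em fibered concordant} if there is an admissible pair $(N,\Phi)$ such that
\[\bdry N=-S_0\cup(S^1\times[0,1])\cup S_1\qquad\text{and}\qquad\Phi|_{\bdry N}=\phi_0\cup\mathrm{id}\cup\phi_1.\]
By the Wang sequence, this says that the knots cobound an annulus in a homology $S^3\times[0,1]$ whose exterior fibers over the circle, extending the two given fibrations and the meridional projection along the annulus.

Fibered concordance is an equivalence relation compatible with connected sum. Indeed, when two such manifolds $N$ and $N'$ are glued along a connected surface, the first homology of the result is a quotient of $H_1(N)\oplus H_1(N')$. If $J\leq_h K$ with $K$ fibered, then $J$ and $K$ are fibered concordant. To see this, take $N$ to be the compression body from (A). Its first homology is a quotient of that of the fiber of $K$, where the monodromy is acyclic because $\Delta_K(1)=\pm1$.

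\begin{theorem}\label{thm:main}
For fibered knots $K_0$ and $K_1$ in $S^3$, the following are equivalent.
\begin{enumerate}[(1)]
\item There is a fibered knot $K$ with $K_0\leq_h K$ and $K_1\leq_h K$.
\item $K_0$ and $K_1$ are fibered concordant.
\item $U\leq_h K_1\#-K_0$.
\item There is a knot $J$ with $J\leq_h K_0$ and $J\leq_h K_1$.
\end{enumerate}
Each fibered concordance class contains exactly one minimal knot, and this knot is a predecessor of every knot in the class.
\end{theorem}
\begin{proof}
We have just seen that (1) implies (2).

Given (2), the surface $\bdry N$ is the fiber of $K_1\#-K_0$ capped with a disk, and $\Phi|_{\bdry N}$ is its monodromy extended by the identity. By Theorem~\ref{thm:handlebody} this map extends over a handlebody. That is, the monodromy of $K_1\#-K_0$ compresses to the identity of a disk, and (A) gives (3). Conversely, given (3), the handlebody supplied by (A) is a fibered concordance.

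Two minimal knots that are fibered concordant satisfy (3), so they are equal by Lemma~\ref{lem:minimal}(2). Every fibered knot has a minimal predecessor, and this lies in its class. This proves the final assertion and shows that (2) implies (4).

Finally, given (4), the fibered knot $K=K_0\#-J\#K_1$ satisfies $K_0\leq_h K_0\#-J\#J\leq_h K$, and likewise $K_1\leq_h K$. So (1) holds.
\end{proof}

Theorem~\ref{thm:unique} follows, since all the predecessors of a fibered knot lie in its fibered concordance class.

Every slice knot lies below a ribbon knot, and the Slice-Ribbon Conjecture asserts that such knots are themselves ribbon. Taking $K_0=U$ in Theorem~\ref{thm:main} gives the $\leq_h$ form of this assertion whenever the ribbon knot is fibered.

\begin{corollary}\label{cor:slice}
A knot $K$ satisfies $U\leq_h K$ if it is a predecessor of a fibered ribbon knot, or if it is fibered and its fibration extends over the exterior of a slice disk in a homology $4$--ball, meridionally along the disk. In particular, $U\leq_h K$ if $J$ and $K\#J$ are both fibered ribbon knots. \qed
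\end{corollary}

Lemma~\ref{lem:minimal}(1) lists the minimal knots, so it determines the group of fibered concordance classes under connected sum. Agol and Ren give an algorithm to find all the predecessors of a fibered knot \cite[Corollary 1.11]{agolren}, and by Theorem~\ref{thm:main}(4) this decides the relation.

\begin{corollary}\label{cor:group}
The group of fibered knots in $S^3$ modulo fibered concordance is the direct sum of one copy of $\Z$ for each pair $P\neq-P$ of prime minimal fibered knots and one copy of $\Z/2$ for each prime minimal fibered knot with $P=-P$. There is an algorithm to decide whether two fibered knots are fibered concordant. \qed
\end{corollary}

Together with Baker's minimality lemma \cite[Lemma 2]{baker}, Theorem~\ref{thm:main} also gives the following.

\begin{corollary}\label{cor:tight}
A fibered knot supporting the tight contact structure on $S^3$ is a predecessor of every knot fibered concordant to it. No fibered knot has two distinct such predecessors. \qed
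\end{corollary}

\begin{remark}\label{rem:square}
The fiber of a slice disk as in Corollary~\ref{cor:slice} can be far from a handlebody. The closed monodromy of the square knot has order $6$, and its quotient is a sphere with cone points of orders $2,2,3,3$; see \cite{meierzupan}. Fill this sphere with a ball containing an essential two-string tangle whose strings join cone points of equal order, and let $N$ be the corresponding $\Z/6$ branched cover. The first homology of the tangle exterior is generated by meridians. So the boundary of the mapping torus carries its first homology, and $N$ with its deck transformation is admissible. Yet $\bdry N$ is incompressible, by the equivariant loop theorem. In Lemma~\ref{lem:sink} this $N$ is a single periodic piece, and the proof replaces the tangle by a trivial one.
\end{remark}

Agol and Ren ask whether two concordant fibered knots always lie below a common fibered knot \cite[Question 1.15]{agolren}. By Theorem~\ref{thm:main}, the $\leq_h$ version of their question is equivalent to the following one. An affirmative answer would extend our answer to Gordon's question to all concordances between fibered knots.

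\begin{question}
Does every slice fibered knot $K$ satisfy $U\leq_h K$?
\end{question}

\end{document}
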